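\documentclass[12pt,twoside]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customtheorem}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\ZZ}{{\widehat{\mathbb Z}}}
\newcommand{\LL}{{\widehat{\mathbb L}}}
\def\Aut{\operatorname{Aut}}
\def\Out{\operatorname{Out}}
\def\Link{\operatorname{Link}}
\def\GT{\widehat{\operatorname{GT}}}
\def\G{{\Gamma}}
\def\PG{{\mathrm{P}\Gamma}}
\def\kG{{\check\Gamma}}
\def\kPG{{\mathrm{P}\check\Gamma}}
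\def\hG{{\widehat\Gamma}}
\def\hPG{{\mathrm{P}\widehat\Gamma}}
\def\kC{{\check C}}
\def\hI{{\hat I}}
\def\g{{\gamma}}
\def\s{{\sigma}}
\def\ssm{\smallsetminus}
\def\co{\colon\thinspace}

\begin{document}

\title[Open subgroups of profinite mapping class groups]{Automorphisms of open subgroups of\\ profinite mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be an orientable surface of genus $g$ with $n$ punctures and Euler characteristic at most $-3$. Boggi described, in terms of the Grothendieck-Teichm\"uller group $\GT$, the automorphisms of the procongruence mapping class group $\kG(S)$ which satisfy an inertia condition. We remove this condition for $g\leq 2$, where $\kG(S)$ is the profinite completion $\hG(S)$, and we do so for all open subgroups at once: every isomorphism between open subgroups of $\hG(S)$ extends to an automorphism of $\hG(S)$ satisfying the inertia condition. In particular, for the full and the pure groups,
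\[\Out(\hG(S))\cong\GT\qquad\mbox{and}\qquad\Out(\hPG(S))\cong\Sigma_n\times\GT.\]
For $g\geq 3$, we prove the same extension theorem for $\kG(S)$ under a hypothesis on only $g-1$ Dehn twists.
\end{abstract}

\maketitle

\section{Introduction}
Let $S=S_{g,n}$ be an oriented surface of genus $g(S)=g$ with $n(S)=n$ punctures and Euler characteristic $\chi(S)<0$, and put $d(S)=3g-3+n$. We write $\G(S)$ and $\PG(S)$ for its mapping class group and its pure mapping class group. Our results concern the surfaces with $\chi(S)\leq -3$. These are the surfaces with $d(S)>1$ other than $S_{1,2}$ and $S_2=S_{2,0}$, and the groups of the two exceptions are commensurable with those of $S_{0,5}$ and $S_{0,6}$.

For such a surface, Ivanov, Korkmaz and Luo proved that every isomorphism between finite index subgroups of $\G(S)$ comes from a diffeomorphism of $S$ (cf.\ \cite{Ivanov}, \cite{Korkmaz}, \cite{Luo}). The argument starts from a group-theoretic characterization of the powers of Dehn twists, which rests on the Nielsen-Thurston classification.

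No such classification is available for the profinite completions $\hG(S)$ and $\hPG(S)$, nor for the \emph{procongruence} completions $\kG(S)$ and $\kPG(S)$, which are the closures of $\G(S)$ and $\PG(S)$ in $\Out(\widehat{\pi_1(S)})$. The two completions agree for $g\leq 2$ (cf.\ \cite{Asada}, \cite{hyp}). For these groups, the preservation of Dehn twists is usually imposed as a hypothesis, the \emph{inertia condition}. Let $\hI_\g$ be the procyclic group generated by the Dehn twist $\tau_\g$. A superscript $\I_0$ indicates the automorphisms which preserve the conjugacy class of $\hI_\g$ for $\g$ nonseparating; for $g=0$, this is no restriction. Boggi proved in \cite[Theorem~A]{Boggi} that, for $\chi(S)\leq -3$,
\begin{equation}\label{boggi}
\Out^{\I_0}(\kG(S))\cong\GT\qquad\mbox{and}\qquad\Out^{\I_0}(\kPG(S))\cong\Sigma_n\times\GT,
\end{equation}
where $\GT$ is the profinite Grothendieck-Teichm\"uller group and $\Sigma_n$ the symmetric group. Whether the inertia condition can be dropped in positive genus is singled out there as a major open problem.

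We solve this problem in genus $1$ and $2$. In fact, in genus $\leq 2$, we obtain the profinite analogue of the full theorem of Ivanov, Korkmaz and Luo:

\begin{customtheorem}{A}Let $S$ and $S'$ have genus $\leq 2$ and Euler characteristic $\leq -3$.
\begin{enumerate}
\item If $\hG(S)$ and $\hG(S')$ have isomorphic open subgroups, then $S\cong S'$.
\item Every isomorphism between two open subgroups of $\hG(S)$ is the restriction of a unique automorphism of $\hG(S)$, and this automorphism lies in $\Aut^{\I_0}(\hG(S))$.
\item There are isomorphisms $\Out(\hG(S))\cong\GT$ and $\Out(\hPG(S))\cong\Sigma_{n(S)}\times\GT$.
\end{enumerate}
\end{customtheorem}

\begin{remark}
In genus $0$, item (iii) is due to Harbater and Schneps \cite{HS} and to Hoshi, Minamide and Mochizuki \cite{HMM}. The automorphism groups for $S_{1,2}$ and $S_2$ reduce to genus $0$ by a hyperelliptic involution and were found in \cite{MN} and \cite{Boggi}. To our knowledge, (iii) is new for $S_{1,n}$ with $n\geq 3$ and for $S_{2,n}$ with $n\geq 1$, and (ii) is new already in genus $0$. For explicit actions of $\GT$ in positive genus, cf.\ \cite{LNS}.
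\end{remark}

For $g\geq 3$, we do not remove the inertia condition. We show that it is enough to check it on finitely many curves, even for a map defined only on an open subgroup:

\begin{customtheorem}{B}Let $g(S)\geq 3$ and let $\phi\co U\to V$ be an isomorphism between open subgroups of $\kG(S)$. Suppose that there are $g(S)-1$ disjoint curves on $S$, with connected complement, such that, for each of them, $\phi(U\cap\hI_\g)$ is commensurable with the procyclic group generated by some profinite Dehn twist. Then $\phi$ is the restriction of a unique automorphism of $\kG(S)$, and this automorphism lies in $\Aut^{\I_0}(\kG(S))$.
\end{customtheorem}

The proofs have three steps. The main one (Section~\ref{kernels}) shows that, in genus $\leq 2$, an isomorphism of open subgroups preserves the kernels of the maps which forget a puncture. For full configuration space groups, results of this kind are due to Mochizuki and Tamagawa \cite{MT} and to \cite{HMM}. We follow a different route, which works for arbitrary open subgroups. By a rank count, the preimage of such a kernel meets the group of multitwists of each pants decomposition in a line. We classify these systems of lines by a cohomological estimate for the group generated by five twists on $S_{0,5}$. Abelian subgroups of maximal rank were used earlier in this subject in \cite{HMM} and \cite{Hig}.

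In the second step (Section~\ref{inertia}), we recognize Dehn twists by their centralizers in these kernels. In the third (Section~\ref{extension}), we extend the isomorphism to the whole group by means of the procongruence curve complex. The isomorphisms~\eqref{boggi} are used only at the very end, to identify a quotient with $\GT$.

\subsection{An application to Grothendieck-Teichm\"uller theory}
The open subgroups of $\hG(S)$ are the geometric fundamental groups of the level structures over the moduli stack of curves. Theorem~A determines the outer automorphisms of all of them:

\begin{customtheorem}{C}For $g(S)\leq 2$, $\chi(S)\leq -3$ and $U$ an open subgroup of $\hG(S)$, there is an exact sequence
\[1\to N_{\hG(S)}(U)/U\to\Out(U)\to\GT,\]
and the image of $\Out(U)$ has finite index in $\GT$.
\end{customtheorem}

\section{Notations and preliminary results}
\subsection{Conventions}
A \emph{curve} is the isotopy class of an essential nonperipheral simple closed curve. The simplices of the curve complex $C(S)$ are the \emph{multicurves}; the maximal ones, with $d(S)$ curves, are the \emph{pants decompositions}. Surfaces are connected, except possibly the surfaces $S\ssm\s$, on which each curve of $\s$ leaves two punctures. If $S\ssm\s$ is connected, $\s$ is \emph{nonseparating}. Two curves of a pants decomposition are \emph{adjacent} if they bound a common pair of pants. A curve is a \emph{loop} if both of its sides lie in the same pair of pants.

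Subgroups of profinite groups are closed, homomorphisms are continuous, and $\langle\,\cdot\,\rangle$ denotes a closed subgroup. We write $A\sim B$ if $A\cap B$ is open in both $A$ and $B$. A \emph{virtual isomorphism} is an isomorphism $\phi\co U\to V$ between open subgroups. We shrink $U$ freely and write $\phi(A)$ for $\phi(U\cap A)$. If $A$ and $B$ are normal and $\phi(A)\sim B$, then $\phi$ induces a virtual isomorphism of the quotients.

\subsection{The procongruence curve complex}
The procongruence curve complex $\kC(S)$ of \cite{B3} is a simplicial profinite complex with a continuous action of $\kG(S)$, in which $C(S)$ is dense. Its vertices are the \emph{profinite curves} and parameterize the profinite Dehn twists, by $\tau_{x\g}=x\tau_\g x^{-1}$. For a simplex $\s$, let $\hI_\s=\langle\tau_\g\mid\g\in\s\rangle$. Automorphisms of $\kC(S)$ are assumed continuous. We use the following results of Boggi and of Boggi and Funar (cf.\ \cite[Sections~3, 4 and~6]{B3} and \cite[Theorem~4.10, Corollary~4.12, Theorems~4.14 and~5.5]{BF}).

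\begin{theorem}\label{facts}\leavevmode
\begin{enumerate}
\item The orbits of $\kG(S)$ (resp.\ $\kPG(S)$) on $\kC(S)$ correspond bijectively to those of $\G(S)$ (resp.\ $\PG(S)$) on $C(S)$. The stabilizer of $\s\in C(S)$ is the closure of its discrete stabilizer.
\item For $\s\in C(S)$, the group $\hI_\s$ is a free $\ZZ$-module on the twists about the curves of $\s$, and the stabilizer of these curves with their orientations is a central extension
\[1\to\hI_\s\to\kPG(S)_{\vec\s}\to\kPG(S\ssm\s)\to 1.\]
The link of $\s$ is $\kC(S\ssm\s)$. Here one takes the product, resp.\ the join, over the components of $S\ssm\s$.
\item For $m\in\Z\ssm\{0\}$, the centralizer of $\tau_\g^m$ is the stabilizer of $\g$. Profinite curves span a simplex if and only if some nonzero integer powers of their twists commute pairwise.
\item For $\chi(S)\leq -3$, open subgroups of $\kG(S)$ have trivial centralizer. In particular, $\kG(S)$ acts faithfully on $\kC(S)$.
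\item For $\chi(S)\leq -3$, automorphisms of $\kC(S)$ preserve the topological types of simplices, and so the homeomorphism types of their complements.
\end{enumerate}
\end{theorem}

By (ii) and (iii), we have:
\begin{equation}\label{member}
\mbox{if an open subgroup of $\hI_\g$ is contained in $\hI_\s$, then $\g\in\s$.}
\end{equation}

\subsection{Forgetting a puncture}\label{birman}
Let $P$ be a puncture of $S$ and assume that the surface $S_P$ obtained by filling it in is hyperbolic. Let $\Pi_P$ be the profinite completion of $\pi_P=\pi_1(S_P,P)$. There is an exact sequence
\[1\to\Pi_P\to\kPG(S)\to\kPG(S_P)\to 1,\]
and $\kPG(S)$ acts faithfully on $\Pi_P$ by conjugation (cf.\ \cite[Theorem~2.4]{hyp}, \cite[Section~3]{B3}).

A \emph{$P$-pair} consists of two curves $v,w$ on $S$ bounding an annulus whose only puncture is $P$. Then $\tau_v\tau_w^{-1}\in\pi_P$. For a curve $c$ on $S_P$, let $T_c$ be the graph whose vertices are the curves on $S$ which become $c$ on $S_P$ and whose edges are the $P$-pairs. This is the Bass-Serre tree of the splitting of $\pi_P$ along $c$ (cf.\ \cite[Section~7]{KLS}). The stabilizer $\pi_v\leq\pi_P$ of a vertex $v$ is the fundamental group of the component of $S_P\ssm v$ which contains $P$. Since surface groups are subgroup separable, its closure $\Pi_v$ is a free profinite group of rank $\geq 2$. It is centralized by $\tau_v$.

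\subsection{Hyperelliptic identifications}\label{hyper}
The quotient of $\G(S_2)$ by the hyperelliptic involution is $\G(S_{0,6})$. The corresponding quotient of $\G(S_{1,2})$ is isomorphic to $\PG(S_{1,2})$ and is the stabilizer in $\G(S_{0,5})$ of a puncture $P_0$. In both cases the curve complexes are equivariantly isomorphic (cf.\ \cite{Luo}, \cite[Chapter~9]{FM}). A nonseparating Dehn twist goes to the braid twist (half-twist) about the corresponding curve, and a separating one to the square of the Dehn twist. The separating curves of $S_{1,2}$ correspond to the curves which enclose $P_0$ and one other puncture. All of this passes to the profinite completions.

\subsection{Profinite surface groups}
A \emph{profinite surface group} is the profinite completion of the fundamental group of a hyperbolic surface of finite type. The next lemma is well known.

\begin{lemma}\label{surface}Let $\Pi$ be a profinite surface group and $p$ a prime.
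\begin{enumerate}
\item $\Pi$ is torsion free, does not contain $\Z_p^2$, and $\dim H^2(B,\F_p)\leq 1$ for all $B\leq\Pi$.
\item A nontrivial topologically finitely generated normal subgroup of $\Pi$ is open.
\item A nontrivial normal subgroup $M$ of $\Pi$ contains $\Z_p$ and has trivial centralizer in $\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}(i): Surface groups are good, so $\operatorname{cd}\Pi\leq 2$ and $\Pi$ is torsion free. The group $H^2(B,\F_p)$ is the direct limit of the groups $H^2(K,\F_p)$, for $K\supseteq B$ open. These have dimension $\leq 1$ and the transition maps multiply by the index. If the limit is nonzero, then the surface is closed and $B$ has index prime to $p$ in some $K$. Hence $B$ surjects onto $H_1(K,\F_p)$, of dimension $\geq 4$, and $B\not\cong\Z_p^2$.

(ii): This is \cite[Theorem~1.5]{MT}.

(iii): Let $1\neq x\in M$ and $1\neq y\in\Pi$, and take an open normal subgroup $K$ containing neither. The $\Pi/K$-module $H=H_1(K,\Z_p)\otimes\Q_p$ contains the regular representation. Hence $(y-1)(x-1)H\neq 0$. But $(x-1)H$ lies in the span of the image of $M\cap K$. So $M\cap K$ surjects onto $\Z_p$, and therefore contains $\Z_p$, and $y$ does not centralize $M$.
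\end{proof}

\begin{lemma}\label{rank}For $g(S)\leq 2$, if $\kG(S)$ contains $\Z_p^r$, then $r\leq d(S)$.
\end{lemma}

\begin{proof}The group $\hG(S_{1,1})$ is virtually free. By Sections~\ref{birman} and~\ref{hyper}, an open subgroup of $\kG(S)$ is thus an iterated extension of $d(S)$ profinite surface groups. Apply Lemma~\ref{surface}~(i).
\end{proof}

\begin{lemma}\label{indec}Let $d(S)\geq 1$ and assume that $n(S)\geq 1$ or $S=S_2$. An infinite normal subgroup $M$ of an open subgroup $U$ of $\kG(S)$ has finite centralizer in $U$.
\end{lemma}

\begin{proof}We may shrink $U$. The case $d(S)=1$ then follows from Lemma~\ref{surface}~(iii), and $S_2$ can be replaced by $S_{0,6}$. Otherwise, let $U\leq\kPG(S)$ be normal and put $K=U\cap\Pi_P$ for a puncture $P$. If $u\in U$ centralizes $K$, then $[u,\Pi_P]\subseteq Z_{\Pi_P}(K)=1$, so that $u=1$. Hence $M\cap K\supseteq[M,K]\neq 1$. By Lemma~\ref{surface}~(iii), the normal subgroup $Z_U(M)$ meets $K$ trivially. It then centralizes $K$ and is trivial.
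\end{proof}

\subsection{Pentagons}\label{pentagons}
A curve on $S_{0,5}$ surrounds a unique arc joining two distinct punctures, with which we identify it. Two curves are disjoint when their arcs are disjoint, endpoints included. A \emph{pentagon} is a set of five arcs forming a circle through the five punctures. Numbering the punctures along the circle, we denote its sides by $12,23,34,45,51$. A braid twist about $23$, of either sign, takes it to a pentagon $13,32,24,45,51$, such that $\{12,23,13\}$ and $\{23,34,24\}$ bound unpunctured triangles. We call this move a \emph{flip}.

The group $\G(S_{0,5})$ is transitive on pentagons and is generated by the braid twists about the sides of any one of them. So any two pentagons are joined by a sequence of flips. Every arc lies in a pentagon, and so do any two sides of an unpunctured triangle.

\section{Invariance of the forgetful kernels}\label{kernels}
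This section is devoted to the following result, in which the genus of $S$ is arbitrary.

\begin{theorem}\label{kernelthm}Let $\chi(S),\chi(S')\leq -3$, $g(S')\leq 2$ and $d(S)\geq d(S')$, and let $\phi$ be a virtual isomorphism from $\kG(S)$ to $\kG(S')$. Then $S\cong S'$, and there is a bijection $P\mapsto P'$ between their punctures such that $\phi(\Pi_P)\sim\Pi_{P'}$.
\end{theorem}

\subsection{Thin subgroups}
Fix a prime $p$. In this section all curves are ordinary curves, that is, vertices of $C(S)$. Let $U$ be an open subgroup of $\kPG(S)$, where, for the moment, $S$ may be disconnected. For a multicurve $\s$, let $A_\s$ be the $p$-Sylow subgroup of $U\cap\hI_\s$. We regard it as a lattice in the $\Q_p$-vector space with basis $\s$.

\begin{definition}A normal subgroup $N$ of $U$ is \emph{thin} if:
\begin{enumerate}
\item $N$ does not contain $\Z_p^2$, and $H^2(B,\F_p)$ is finite for all $B\leq N$;
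\item $N\cap A_\s\neq 1$ for every pants decomposition $\s$.
\end{enumerate}
Then $N\cap A_\s$ spans a line $\ell_\s$. Its \emph{support} $s(\s)\subseteq\s$ is the set of curves which occur with nonzero coefficient in a generator of $\ell_\s$.
\end{definition}

Shrinking $U$ affects neither thinness nor the lines. For pants decompositions $\s,\s'$, we clearly have:
\begin{equation}\label{same}
s(\s)\subseteq\s'\quad\Longrightarrow\quad\ell_{\s'}=\ell_\s.
\end{equation}

Let $\nu\subset\s$ be a multicurve not containing $s(\s)$. Then $N\cap A_\nu=1$, so that $N\cap\hI_\nu$ has order prime to $p$. Dividing by such a group preserves both $p$-Sylow subgroups and $\F_p$-cohomology. Hence the image of $N\cap\kPG(S)_{\vec\nu}$ in $\kPG(S\ssm\nu)$ is thin. We call it the \emph{restriction} of $N$ to $S\ssm\nu$. For every pants decomposition $\s'\supset\nu$, its line at $\s'\ssm\nu$ is the projection of $\ell_{\s'}$.

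\begin{lemma}\label{adjacent}Any two curves $\alpha,\beta\in s(\s)$ are adjacent in $\s$.
\end{lemma}

\begin{proof}Otherwise, restrict $N$ to the complement of $\s\ssm\{\alpha,\beta\}$, where $\alpha$ and $\beta$ lie in distinct components of modular dimension $1$. After shrinking $U$, we get a thin subgroup $M$ of a product $F_1\times F_2$ of nonabelian free profinite groups, which projects nontrivially to both factors. Then $M\cap F_i\supseteq[M,F_i]\neq 1$ for $i=1,2$. By Lemma~\ref{surface}~(iii), $M$ contains $\Z_p^2$, a contradiction.
\end{proof}

\subsection{Thin subgroups in modular dimension $2$}
Let $N\lhd U$ be thin, with $U$ open in $\hPG(S_{0,5})$, and let $\psi\co U\to U/N$ be the projection. Call a curve $\g$ \emph{null} if $N\cap A_\g\neq 1$. Two disjoint curves are never both null. If $v,w$ are disjoint and neither is null, then $s(\{v,w\})=\{v,w\}$, and so:
\begin{equation}\label{comm}
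\psi(A_v)\sim\psi(A_w)\cong\Z_p.
\end{equation}

The following lemma is the heart of the proof. It is a profinite counterpart of the existence of surface subgroups in the commutator subgroup of the right-angled Artin group of a pentagon (cf.\ \cite{SDS}).

\begin{lemma}\label{twonull}Every pentagon has exactly two null sides, and they have a common endpoint.
\end{lemma}

\begin{proof}Among any three sides, two are disjoint. So it is enough to show that at least two sides are null. Suppose that a pentagon $\g_1,\dots,\g_5$ has at most one null side. Its other sides span a connected subgraph of $C(S_{0,5})$. By~\eqref{comm}, there are an element $z\in U/N$, with $\langle z\rangle\cong\Z_p$, and elements $1\neq t_i\in A_{\g_i}$ such that $\psi(t_i)=1$ if $\g_i$ is null and $\psi(t_i)=z$ otherwise. Put $B=\langle t_1,\dots,t_5\rangle$ and $B_0=B\cap N$, so that $B/B_0=\langle z\rangle$. All cohomology below has coefficients in $\F_p$.

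The twists $\tau_{\g_i}$ form a basis of $H_1(\PG(S_{0,5}),\Z)\cong\Z^5$. Hence there is an epimorphism $B\to\Z_p^5$ taking the $t_i$ to a basis, and $H^1(B)$ has a basis $e_1,\dots,e_5$ dual to the $t_i$. There are five pairs $\{i,j\}$ such that $\g_i$ and $\g_j$ are disjoint. For each of them, $e_i\cup e_j$ is nonzero on $\langle t_i,t_j\rangle\cong\Z_p^2$ and is zero on the other four subgroups of this form. Therefore $\dim H^2(B)\geq 5$.

On the other hand, the Hochschild-Serre spectral sequence gives exact sequences
\[0\to H^{k-1}(B_0)_z\to H^k(B)\to H^k(B_0)^z\to 0,\]
where the subscript and the superscript denote coinvariants and invariants. As $\hPG(S_{0,5})$ is an extension of free profinite groups, $H^3(B)=0$, and so $H^2(B_0)_z=0$. For a finite module, invariants and coinvariants have the same dimension. Since $H^2(B_0)$ is finite, we get $H^2(B_0)^z=0$ and then $H^2(B)=H^1(B_0)_z$.

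The case $k=1$ gives $\dim H^1(B_0)^z=4$. The module $H^1(B_0)$ is the directed union of its finite submodules $M$, and $\dim M_z=\dim M^z\leq 4$ for each of them. Passing to the limit, $\dim H^2(B)\leq 4$, a contradiction.
\end{proof}

\begin{lemma}\label{apex}There is a puncture $P$ such that the null arcs are exactly those ending at $P$.
\end{lemma}

\begin{proof}Call the common endpoint of the null sides the \emph{apex} of a pentagon. It is enough to show that the flip from $12,23,34,45,51$ to $13,32,24,45,51$ preserves the apex. In both pentagons, the apex is $5$, $4$ or $1$ according to whether the null arcs among $45$ and $51$ are both, only the first, or only the second. By symmetry, it remains to exclude that the apex changes from $2$ to $3$.

In that case, the three sides $12,23,13$ of an unpunctured triangle would be null. An arc outside the triangle, from one of its vertices to $4$ or $5$, is disjoint from the opposite side and so is not null. Four such arcs, joining $1$ to $4$ to $2$ and $3$ to $5$ to $1$, form a pentagon together with $23$. This pentagon has only one null side, against Lemma~\ref{twonull}.
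\end{proof}

\begin{proposition}\label{dimtwo}Let $N$ be a thin subgroup for the surface $S$.
\begin{enumerate}
\item For $S=S_{0,5}$, there is a puncture $P$ such that $\ell_{\{v,w\}}=\Q_p(v-w)$ for all $P$-pairs $\{v,w\}$, while $s(\s)$ is a single curve for all other pants decompositions $\s$.
\item For $S=S_{1,2}$, if $s(\s)=\s$ for one pair $\s$ of disjoint nonseparating curves, then $\ell_{\{v,w\}}=\Q_p(v-w)$ for all such pairs $\{v,w\}$.
\end{enumerate}
\end{proposition}

\begin{proof}(i): Take $P$ as in Lemma~\ref{apex}. The pants decompositions without a null curve are the $P$-pairs, so we only have to compute their lines. Put $K=U\cap\Pi_P$.

We claim that, for $v$ not null, $\psi(K)$ normalizes all small enough open subgroups of $\psi(A_v)=\langle z\rangle$. The curve $v$ is a vertex of one of the trees $T_c$, and this has no null vertex. By~\eqref{comm}, for $k\in U\cap\pi_P$, the conjugate $\psi(A_{kv})$ of $\langle z\rangle$ by $\psi(k)$ is commensurable with $\langle z\rangle$. So $\psi(k)$ conjugates some $\langle z^{p^i}\rangle$ onto some $\langle z^{p^j}\rangle$. Comparing orders in finite quotients gives $i=j$. Since $U\cap\pi_P$ is finitely generated and dense in $K$, the claim follows.

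Suppose now that $\ell_{\{v,w\}}\neq\Q_p(v-w)$ for a $P$-pair $\{v,w\}$. For small $a\in\Z_p\ssm\{0\}$, the element $(\tau_v\tau_w^{-1})^a\in K$ has an image of infinite order in $\psi(A_{\{v,w\}})$, a group of rank one. Hence $\psi(K)$ contains an open subgroup of $\psi(A_v)$.

Choose a null curve $\delta$ disjoint from $v$, and a curve $v'$ disjoint from $\delta$ which meets $v$ twice. Then $v'$ is not null. By the above, there are $1\neq t\in A_v$ and $1\neq t'\in A_{v'}$ such that $\psi(t)$ normalizes $\langle\psi(t')\rangle$. So the second derived subgroup $B''$ of $B=\langle t,t'\rangle$ lies in $N$. The twists $\tau_v,\tau_{v'}$ project to a basis of the free profinite group $\hPG(S_P)$. The image of $B$ in its maximal pro-$p$ quotient is thus a nonabelian free pro-$p$ group. It follows that $B''$ contains a copy of $\Z_p$ which injects into $\hPG(S_P)$. This copy commutes with $N\cap A_\delta\subset\Pi_P$, so that $N$ contains $\Z_p^2$, a contradiction.

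(ii): By Section~\ref{hyper}, we may regard $N$ as a thin subgroup for $S_{0,5}$. The pairs of disjoint nonseparating curves become the $P_0$-pairs, and both coordinates of their lines are divided by $2$. The hypothesis forces $P=P_0$ in (i), and the conclusion follows.
\end{proof}

\subsection{Thin subgroups in general}
\begin{proposition}\label{tree}Let $\chi(S)\leq -3$ and let $N$ be a thin subgroup for $S$. Then there are a puncture $P$ of $S$ and a curve $c$ on $S_P$ such that $\ell_\s=\Q_p(v-w)$ whenever $\s$ contains an edge $\{v,w\}$ of $T_c$.
\end{proposition}

\begin{proof}\emph{Step 1: every support has at most two curves.} Suppose that $\alpha,\beta,\g\in s(\s)$ are distinct, with coefficients $a_\alpha,a_\beta,a_\g$. By Lemma~\ref{adjacent}, they are pairwise adjacent. None is a loop, since a loop is adjacent to at most one curve. So $\alpha$ and $\beta$ lie in a component of the complement of $\s\ssm\{\alpha,\beta\}$ which is either $S_{0,5}$, or $S_{1,2}$ with both curves nonseparating. Restricting $N$ to it, Proposition~\ref{dimtwo} gives $a_\alpha=-a_\beta$. Likewise $a_\beta=-a_\g$ and $a_\g=-a_\alpha$, which is absurd.
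\smallskip

\emph{Step 2: some support is a $P$-pair $\{v,w\}$, with line $\Q_p(v-w)$.} Choose a pants decomposition $\s$ without loops. For $g\geq 1$, one can take as dual graph a cycle with $g-1$ chords and $n$ legs. Let $\alpha\in s(\s)$. There are at least three pairs of pants, so there is $\beta\in\s$ such that, for $\nu=\s\ssm\{\alpha,\beta\}$, the component $Y$ of $S\ssm\nu$ containing $\alpha$ is $S_{0,5}$. Let $P$ be the puncture of $Y$ given by Proposition~\ref{dimtwo}~(i) for the restriction of $N$. Let $\{v,w\}$ be a $P$-pair in $Y$ and $\s'=\nu\cup\{v,w\}$. By Step~1, $\ell_{\s'}=\Q_p(v-w)$.

We have to show that $P$ is a puncture of $S$. Otherwise, it is a side of a curve $\epsilon\in\nu$. The pair of pants $\Delta$ bounded by $v,w,P$ is the only one of $\s'$ bounded by both $v$ and $w$. Let $\Delta'\neq\Delta$ lie on the other side of $\epsilon$, with remaining ends $f_1,f_2$. At most one of these is a side of $v$ or $w$, so we can number them in such a way that $f_1$ is not a side of $w$ and $f_2$ is not a side of $v$. In the four-holed sphere $\Delta\cup_\epsilon\Delta'$, replace $\epsilon$ by a curve separating $v,f_1$ from $w,f_2$. In the new pants decomposition, $v$ and $w$ are not adjacent. This contradicts~\eqref{same} and Lemma~\ref{adjacent}.
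\smallskip

\emph{Step 3: propagation.} Let $c$ be the image of $v$ in $S_P$. As $T_c$ is connected, it is enough to show that, if an edge $\{v,w\}$ has the required property, so does every edge $\{v,w'\}$. The edges at $v$ correspond to the simple arcs in $S\ssm v$ from $P$ to a side of $v$. Any two such arcs $b,b'$ are joined by a chain of such arcs in which consecutive terms have disjoint interiors: follow $b$ from $P$ to its first intersection with $b'$, continue along $b'$, and use induction on the intersection number.

So we may assume that the arcs of $w\neq w'$ have disjoint interiors. Their union is an essential simple arc of $S_P\ssm v$, and hence is disjoint from a pants decomposition $\nu$ of $S_P\ssm v$. The component of $S\ssm\nu$ containing $P$ has modular dimension $2$ and contains the $P$-pairs $\{v,w\}$ and $\{v,w'\}$. The restriction of $N$ to it has the line $\Q_p(v-w)$ at the first pair. By Proposition~\ref{dimtwo}, it has the line $\Q_p(v-w')$ at the second. We conclude by Step~1 and~\eqref{same}.
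\end{proof}

\subsection{Proof of Theorem~\ref{kernelthm}}
We may assume that $\phi\co U\to V$ is an isomorphism between open subgroups of the pure groups. By Lemma~\ref{rank}, $d(S)=d(S')$. Let $Q$ be a puncture of $S'$; there is one, since $g(S')\leq 2$ and $\chi(S')\leq -3$. Put $N=\phi^{-1}(\Pi_Q)$. This is a profinite surface group, and $U/N$ is isomorphic to an open subgroup of $\kPG(S'_Q)$. By Lemma~\ref{rank}, $U/N$ does not contain $\Z_p^{d(S)}$. Together with Lemma~\ref{surface}~(i), this shows that $N$ is thin.

Take $P$ and $c$ as in Proposition~\ref{tree} and a vertex $v$ of $T_c$. Let $\psi\co U\to U/N$ be the projection and $K=U\cap\Pi_P$. For $k\in U\cap\pi_P$, following the path from $v$ to $kv$ in $T_c$, we find that
\[\psi(k\tau_v^ak^{-1})=\psi(\tau_{kv}^a)=\psi(\tau_v^a)\]
for all small enough $a\in\Z_p$. Since $U\cap\pi_P$ is finitely generated, $\psi(K)$ centralizes an open subgroup of $\psi(A_v)\cong\Z_p$. By Lemma~\ref{indec}, the normal subgroup $\psi(K)$ of $U/N$ is finite. So $K\cap N$ is open in $\Pi_P$. It is then a nontrivial finitely generated normal subgroup of $N$, and is open in $N$ by Lemma~\ref{surface}~(ii). Thus $\phi(\Pi_P)\sim\Pi_Q$.

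For distinct punctures $Q,R$ of $S'$, the image of $\Pi_R$ in $\kPG(S'_Q)$ is infinite, so $\Pi_Q\not\sim\Pi_R$. The assignment $Q\mapsto P$ is therefore injective. Hence $n(S)\geq n(S')$ and $g(S)\leq g(S')\leq 2$. We can now exchange $S$ and $S'$, and the theorem follows.\qed

\section{The inertia condition}\label{inertia}
\begin{definition}A virtual isomorphism $\phi$ between procongruence mapping class groups \emph{respects} a profinite curve $\g$ if $\phi(\hI_\g)\sim\hI_{\g'}$ for some profinite curve $\g'$. It is \emph{inertial} if $\phi$ and $\phi^{-1}$ respect all profinite curves.
\end{definition}

By~\eqref{member}, $\g'$ is unique. If $\phi\co U\to V$ respects $\g$ and $u\in U$, then $\phi$ respects $u\g$, and $(u\g)'=\phi(u)\g'$. Every $U$-orbit meets $C(S)$, so it is enough to consider ordinary curves. In this section, we prove:

\begin{theorem}\label{inertial}Let $\chi(S)\leq -3$. A virtual automorphism $\phi$ of $\kG(S)$ is inertial in each of the following cases:
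\begin{enumerate}
\item $g(S)\leq 2$;
\item $g(S)\geq 3$ and $\phi$ respects the curves of a nonseparating multicurve with $g(S)-1$ elements.
\end{enumerate}
\end{theorem}

\subsection{Two lemmas}
The first lemma is a variant of results of combinatorial anabelian geometry (cf.\ \cite{Moc}, \cite{HM}), and the use of positivity on finite covers comes from there.

\begin{lemma}\label{fixed}With the notations of Section~\ref{birman}, let $t\in\kPG(S)$ project to $\tau_c^m\in\kPG(S_P)$, for an integer $m\geq 1$, and let $C$ be the centralizer of $t$ in $\Pi_P$.
\begin{enumerate}
\item There are $x\in\Pi_P$ and a vertex $v$ of $T_c$ such that $C\subseteq x\Pi_vx^{-1}$.
\item If $C$ contains a nonabelian free profinite group, then $t=\tau_{xv}^m$.
\end{enumerate}
\end{lemma}

\begin{proof}(i): Fix a vertex $u$ of $T_c$, so that $t\in\Pi_P\cdot\tau_u^m$. For an open subgroup $K$ of $\Pi_P$, let $S_K\to S_P$ be the associated cover, $c_1,\dots,c_s$ the components of the preimage of $u$, and $G_K=(K\cap\pi_P)\backslash T_c$ their dual graph.

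For $r$ divisible enough, $t^r\in K\cdot\tau_u^{mr}$, and $\tau_u^{mr}$ lifts to a multitwist $\prod\tau_{c_i}^{n_i}$ with all $n_i>0$. Hence the image of $C\cap K$ in $H_1(S_K,\ZZ)$ is killed by the operator $L(z)=\sum n_i(z\cdot c_i)c_i$. For an integral class $z$, we have $z\cdot L(z)=\sum n_i(z\cdot c_i)^2$. So, on $H_1(S_K,\Z)$, the kernel of $L$ is defined by the equations $z\cdot c_i=0$; that is, it is the kernel of the map to $H_1(G_K,\Z)$. By flatness, the same holds over $\ZZ$. Therefore:
\begin{equation}\label{vanish}
\mbox{for every open $K$, the image of $C\cap K$ in $H_1(G_K,\ZZ)$ is trivial.}
\end{equation}

Let now $K$ be normal, and let $R$ be the closed subgroup generated by the groups $K\cap\pi_v$, for $v$ a vertex of $T_c$. Then $\Pi_P/R$ is the profinite completion of the fundamental group of a finite graph of finite groups, whose vertex groups are images of groups $\pi_v$. For $K'$ open with $R\leq K'\leq K$, the abelianization of $K'/R$ is $H_1(G_{K'},\ZZ)$. A nontrivial element of a profinite group survives in the abelianization of some open subgroup containing it. Thus~\eqref{vanish} gives $C\cap K\subseteq R$, and the image of $C$ in $\Pi_P/R$ is finite.

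By a theorem of Zalesskii and Mel'nikov \cite{ZM}, a finite subgroup of such a profinite completion is conjugate into a vertex group. Hence $C\subseteq x\Pi_vx^{-1}K$, for some $x\in\Pi_P$ and $v$ one of the ends of a fixed edge of $T_c$. The pairs $(x,v)$ with this property form a nonempty compact set, which decreases with $K$. A pair in the intersection of these sets proves (i).

(ii): The element $y=t\cdot\tau_{xv}^{-m}\in\Pi_P$ centralizes $C$, and so a nonabelian free profinite group $F$. If $y\neq 1$, then $\langle y\rangle$ contains $\Z_p$ for some prime $p$. As $F$ is center free and contains $\Z_p$, the group $\Pi_P$ would contain $\Z_p^2$, against Lemma~\ref{surface}~(i).
\end{proof}

\begin{lemma}\label{cut}Let $\chi(S)\leq -4$ and assume that Theorem~\ref{inertial}~(i) holds in modular dimension $<d(S)$. Let $\s$ be a nonseparating multicurve with $|\s|\geq\max(2,g(S)-1)$ whose curves are respected by a virtual automorphism $\phi$ of $\kG(S)$. Then $\s'=\{\g'\mid\g\in\s\}$ is a simplex of nonseparating type, and $\phi$ respects every curve $\delta$ disjoint from $\s$.
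\end{lemma}

\begin{proof}By Theorem~\ref{facts}~(iii), $\s'$ is a simplex, and $|\s'|=|\s|$. Composing $\phi$ with an inner automorphism, we may assume that $\s'\in C(S)$. Let $\delta\notin\s$.

Let $\rho$ be $\s$, or $\s$ with one curve removed, and let $\rho'\subseteq\s'$ correspond to it. By Theorem~\ref{facts}~(ii) and~(iii), $\phi$ induces a virtual isomorphism $\phi_\rho$ from $\kPG(S\ssm\rho)$ to $\kPG(S\ssm\rho')$. The surface $S\ssm\rho$ is connected, has genus $\leq 2$, and $3\leq d(S\ssm\rho)<d(S)$. By Lemma~\ref{indec}, exactly one component $Y$ of $S\ssm\rho'$ is not a pair of pants. It has punctures and $d(Y)=d(S\ssm\rho)$, so that $\chi(Y)\leq -3$. Theorem~\ref{kernelthm}, applied to $\phi_\rho^{-1}$, gives $Y\cong S\ssm\rho$. Thus $\chi(Y)=\chi(S)$, and $\rho'$ is nonseparating.

By assumption, $\phi_\rho$ is inertial. So there is a vertex $\delta_\rho$ in the link of $\rho'$ such that
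\[\phi(\hI_{\rho\cup\{\delta\}})\sim\hI_{\rho'\cup\{\delta_\rho\}}.\]
By~\eqref{member}, all the simplices $\rho'\cup\{\delta_\rho\}$ are faces of $\s'\cup\{\delta_\s\}$. Intersecting over all $\rho$, we find that $\phi(\hI_\delta)\sim\hI_\eta$ for a face $\eta$ of this simplex. Comparing ranks, $\eta$ is a vertex.
\end{proof}

\subsection{Proof of Theorem~\ref{inertial}~(i) for $S=S_{0,5}$}
Let $\g$ be a curve and $P$ an endpoint of its arc. Then $\tau_\g\in\Pi_P$, and its centralizer in $\hPG(S)$ surjects onto $\hPG(S_P)$. By Theorem~\ref{kernelthm}, there are a puncture $Q$ and $m\geq 1$ such that $y=\phi(\tau_\g^m)$ lies in $\Pi_Q$ and its centralizer has open image in $\hPG(S_Q)$. By Lemma~\ref{fixed}~(i), for every curve $c$ on $S_Q$, the element $y$ is conjugate into a vertex group of the splitting along $c$.

Let $x_1,\dots,x_4$ be standard peripheral generators of $\pi_Q$, with product $1$, and apply this to the curves $x_1x_2$ and $x_2x_3$. Up to conjugation and renumbering, we get
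\[y\in\langle x_1,x_2\rangle\cap h\langle x_2,x_3\rangle h^{-1}\]
for some $h\in\Pi_Q$. The group $\Pi_Q$ is free on $x_1,x_2,x_3$. Applying the retraction onto $\langle x_1,x_2\rangle$ which kills $x_3$, we see that $y$ lies in a conjugate of $\langle x_2\rangle$. Such a conjugate is a group $\hI_{\g'}$.

So $\phi$ maps an open subgroup of $\hI_\g$ into some $\hI_{\g'}$, and, by equivariance, this holds for all profinite curves $\g$. Likewise, $\phi^{-1}$ maps an open subgroup of $\hI_{\g'}$ into some $\hI_{\g''}$. By~\eqref{member}, $\g''=\g$. Hence $\phi(\hI_\g)\sim\hI_{\g'}$, and, by symmetry, $\phi$ is inertial.

\subsection{Proof of Theorem~\ref{inertial}~(i) for $d(S)\geq 3$}
We use induction on $d(S)$. By Section~\ref{hyper}, the statement for $S_{0,5}$ and $S_{0,6}$ implies the same statement for $S_{1,2}$ and $S_2$. By symmetry, it is enough to show that $\phi$ respects every curve $\g$.

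Suppose first that $\g$ is nonperipheral on $S_P$ for some puncture $P$. By Theorem~\ref{kernelthm}, $\phi(\Pi_P)\sim\Pi_Q$ for some $Q$. The induced virtual isomorphism from $\hPG(S_P)$ to $\hPG(S_Q)$ is inertial by induction. Composing $\phi$ with an inner automorphism, we may thus assume that an open subgroup of $\phi(\hI_\g)$ has a generator $t$ which projects to $\tau_c^m$, for a curve $c$ on $S_Q$ and an integer $m\geq 1$. The twist $\tau_\g$ centralizes the nonabelian free profinite group $\Pi_\g\leq\Pi_P$. So $t$ centralizes a nonabelian free profinite subgroup of $\Pi_Q$. By Lemma~\ref{fixed}~(ii), $t$ is the $m$-th power of a profinite Dehn twist, and $\phi$ respects $\g$.

If there is no such $P$, then $S=S_{2,2}$ and $\g$ encloses the two punctures. Choose a nonseparating multicurve with two elements, disjoint from $\g$. Its curves are respected by the previous case, and Lemma~\ref{cut} shows that $\g$ is respected.

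\subsection{Proof of Theorem~\ref{inertial}~(ii)}
By item (i), Lemma~\ref{cut} applies to $S$. A \emph{cut system} is a nonseparating multicurve with $g(S)$ elements. By Lemma~\ref{cut}, $\phi$ respects the curves of some cut system. By \cite{HT}, any two cut systems are joined by a chain in which consecutive terms share $g(S)-1$ curves. So, by the same lemma, $\phi$ respects the curves of all cut systems, and then all curves disjoint from a cut system. This accounts for every curve. Since $\s'$ is of nonseparating type, $\phi^{-1}$ satisfies the same hypothesis, up to an inner automorphism. Hence $\phi$ is inertial.\qed

\section{Extending inertial isomorphisms}\label{extension}
For $\chi(S)\leq -3$, we regard $\kG(S)$ as a subgroup of $\Aut(\kC(S))$. The last ingredient is:

\begin{theorem}\label{normal}For $\chi(S)\leq -3$, every $f\in\Aut(\kC(S))$ normalizes $\kG(S)$, and conjugation by $f$ lies in $\Aut^{\I_0}(\kG(S))$.
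\end{theorem}

\begin{remark}The groups $\Aut(\kC(S))$ are the subject of Lochak's paper \cite{Lochak}, which shows, in particular, that the quotient by $\hG(S)$ is $\GT$ in genus $0$. We claim no priority for Theorem~\ref{normal}, and give a short proof because we need it in this form for all genera. The device of conjugating a twist and then applying the rigidity of the pants complex is borrowed from \cite[Section~4]{Boggi} and \cite{BF2}.
\end{remark}

\subsection{Modular automorphisms}
Let $\Lambda$ be the profinite completion of $\mathrm{PSL}_2(\Z)$ and $\LL$ the corresponding completion of the set $\mathbb{P}^1(\Q)$ of vertices of the Farey graph. A \emph{ridge} is a simplex of $\kC(S)$ with $d(S)-1$ vertices. For a ridge $\mu\in C(S)$, the slopes on the oriented component of $S\ssm\mu$ of modular dimension $1$ give a homeomorphism $\kappa\co\LL\to\Link(\mu)$. For $x\in\kG(S)$ and $\lambda\in\Lambda$, we call $x\circ\kappa\circ\lambda$ a \emph{chart} at $x\mu$. By Theorem~\ref{facts}~(i), the charts at a given ridge form a single $\Lambda$-orbit. We say that $h\in\Aut(\kC(S))$ is \emph{modular at} a ridge $\mu$ if it takes the charts at $\mu$ to charts at $h(\mu)$.

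The procongruence pants complex has the maximal simplices of $\kC(S)$ as vertices. It is the union of oriented profinite Farey graphs, one for each ridge, parameterized by the charts. By \cite[Theorem~8.1]{BF}, for $\chi(S)\leq -3$, an automorphism of this complex which preserves all these orientations comes from $\kG(S)$. Since each vertex of $\kC(S)$ is an intersection of maximal simplices, we get:
\begin{equation}\label{pants}
\mbox{if $h\in\Aut(\kC(S))$ is modular at every ridge, then $h\in\kG(S)$.}
\end{equation}

For $d(S)=2$, ridges are vertices. As in Luo's treatment \cite{Luo} of the discrete case, pentagons are the tool to use there.

\begin{lemma}\label{modtwo}Let $S=S_{0,5}$ or $S_{1,2}$. A type-preserving automorphism $h$ of $\kC(S)$ which is modular at one vertex is induced by an element of $\kG(S)$.
\end{lemma}

\begin{proof}Let $S=S_{0,5}$. The $\hPG(S)$-orbit of a vertex is recorded by its \emph{label}, the pair of endpoints of an arc. Adjacent vertices have disjoint labels, so labels define a map to the Petersen graph. This graph has no triangles, and $\Sigma_5$ is transitive on its parameterized $5$-cycles. Hence the images under $h$ of the sides of a pentagon have distinct labels. Moreover, composing $h$ with an element of $\G(S)$, we may assume that it preserves the labels of the sides of one pentagon $12,23,34,45,51$.

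Consider a flip along $23$. The arc $13$ is disjoint from $45$, and it shares a pentagon with each of $12$ and $23$. So the label of $h(13)$ is contained in $\{1,2,3\}$ and is neither $\{1,2\}$ nor $\{2,3\}$. Thus $h$ preserves the label of $13$, and likewise that of $24$. By Section~\ref{pentagons} and continuity, $h$ preserves all labels.

For a puncture $P$, let $X_P$ be the set of vertices whose label does not contain $P$. Filling in $P$ gives a continuous equivariant surjection $q_P\co X_P\to\kC(S_P)$, which identifies adjacent vertices. For a curve $c$ on $S_P$, the fiber $q_P^{-1}(c)$ is the closure of the set of vertices of $T_c$, because the stabilizer in $\hPG(S)$ of a vertex of $T_c$ surjects onto the stabilizer of $c$. As $T_c$ is connected, $q_P\circ h$ is constant on this fiber. Applying this to $h\circ x$, for $x\in\hPG(S)$, we see that it is constant on all fibers. So $q_P\circ h=h_P\circ q_P$ for a map $h_P$ of $\kC(S_P)\cong\LL$ to itself.

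If the label of a vertex $v$ contains $P$, then $q_P$ restricts to a bijection $\Link(v)\to\kC(S_P)$ whose inverse is a chart. Therefore $h$ is modular at $v$ if and only if $h_P\in\Lambda$. Every pair of punctures is a label. So, if $h$ is modular at one vertex, then $h_P\in\Lambda$ for all $P$, and $h$ is modular at all vertices. We conclude by~\eqref{pants}.

Let now $S=S_{1,2}$ and let $h$ be modular at $\g$. We may assume that $\g\in C(S)$ and $h(\g)=\g$. The stabilizer of $\g$ in $\hG(S)$ induces on $\Link(\g)$ all of $\Lambda$ if $\g$ is separating. Otherwise, it induces the index $3$ subgroup of $\Lambda$ which preserves the set of separating curves. In both cases, we may then assume that $h$ fixes $\Link(\g)$ pointwise. As an automorphism of $\kC(S_{0,5})\cong\kC(S_{1,2})$, it is then modular at $\g$, and so comes from $\hG(S_{0,5})$. Since it preserves separating curves, it fixes the puncture $P_0$ of Section~\ref{hyper}, and so comes from $\hG(S_{1,2})$.
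\end{proof}

\begin{lemma}\label{modall}For $\chi(S)\leq -3$, an automorphism $h$ of $\kC(S)$ which is modular at one ridge lies in $\kG(S)$.
\end{lemma}

\begin{proof}We may assume that this ridge is in $C(S)$. Let $\alpha,\beta$ be adjacent curves of a pants decomposition $\s$ and let $\nu=\s\ssm\{\alpha,\beta\}$. Then $\Link(\nu)=\kC(Y)$, with $Y=S_{0,5}$ or $S_{1,2}$. By Theorem~\ref{facts}~(v), $\Link(h(\nu))$ can also be identified with $\kC(Y)$, compatibly with charts, and $h$ then induces a type-preserving automorphism of $\kC(Y)$. By Lemma~\ref{modtwo}, $h$ is modular at $\s\ssm\{\alpha\}$ if and only if it is modular at $\s\ssm\{\beta\}$.

As $S$ is connected, $h$ is thus modular either at all ridges of $\s$ or at none. The pants graph is connected (cf.\ \cite{HT}), so $h$ is modular at all ridges of $C(S)$.

The pairs consisting of a ridge and a chart at it form a compact set $X$, since $X$ is a continuous image of finitely many copies of $\kG(S)\times\Lambda$. The set of ridges at which $h$ is modular is the projection of $X\cap h^{-1}X$, and hence is closed. Being dense, it contains all ridges, and~\eqref{pants} applies.
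\end{proof}

\subsection{Proof of Theorem~\ref{normal}}
Let $t$ be a Dehn twist or a braid twist about a curve $\g$. Then $t$ fixes the star of $\g$ pointwise, and so $ftf^{-1}$ fixes the star of $f(\g)$ pointwise. In particular, $ftf^{-1}$ is modular at a ridge containing $f(\g)$, and it lies in $\kG(S)$ by Lemma~\ref{modall}. These twists topologically generate the compact group $\kG(S)$. Hence $f\kG(S)f^{-1}\subseteq\kG(S)$, and the same holds for $f^{-1}$.

For $\g$ nonseparating, Theorem~\ref{facts}~(ii), and~(iv) applied to $S\ssm\g$, show that $\hI_\g$ is the pointwise stabilizer of the star of $\g$ in $\kG(S)$. By Theorem~\ref{facts}~(v), $f(\g)$ is nonseparating too. So $f\hI_\g f^{-1}=\hI_{f(\g)}$, which is a conjugate of $\hI_\g$.\qed

\subsection{Proof of Theorems~A, B and~C}
Item (i) of Theorem~A is contained in Theorem~\ref{kernelthm}, since we may assume $d(S)\geq d(S')$.

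Let $\phi\co U\to V$ be as in Theorem~A~(ii) or in Theorem~B. By Theorem~\ref{inertial}, $\phi$ is inertial. So $f(\g)=\g'$ defines a bijection of the set of profinite curves, with $f(u\g)=\phi(u)f(\g)$ for $u\in U$. This formula shows that $f$ is continuous on each of the finitely many $U$-orbits, which are closed. By Theorem~\ref{facts}~(iii), $f$ and $f^{-1}$ are simplicial. Thus $f\in\Aut(\kC(S))$, and $fuf^{-1}=\phi(u)$ for $u\in U$. By Theorem~\ref{normal}, conjugation by $f$ is an element of $\Aut^{\I_0}(\kG(S))$ which extends $\phi$.

If an automorphism $\Phi$ of $\kG(S)$ is the identity on an open normal subgroup $W$, then $x^{-1}\Phi(x)$ centralizes $W$ for every $x$. By Theorem~\ref{facts}~(iv), $\Phi$ is the identity. So the extension is unique, and Theorem~A~(ii) and Theorem~B are proved.

For $g(S)\leq 2$, it follows that $\Aut(\hG(S))=\Aut^{\I_0}(\hG(S))$ and $\Aut(\hPG(S))=\Aut^{\I_0}(\hPG(S))$. With~\eqref{boggi}, this gives Theorem~A~(iii).

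Finally, by Theorem~A~(ii), $\Aut(U)$ is the stabilizer of $U$ in $\Aut(\hG(S))$. This stabilizer has finite index, because $\hG(S)$ is topologically finitely generated, and it meets the group of inner automorphisms in $N_{\hG(S)}(U)$. Dividing by $U$ and applying Theorem~A~(iii), we obtain Theorem~C.\qed

\end{document}
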